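\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{openproblem}[theorem]{Open Problem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sinc}{\operatorname{sinc}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1.} \textit{#2}}

\begin{document}

\title{\bf From Translation Averaging to the Sharp Excess
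in Covering a Square by Unit Squares}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\cN(L)$ be the least number of unit squares, with rotations and
overlaps allowed, that cover a square of side $L$. In 2006, Soifer
conjectured that $n^2+O(1)$ unit squares do not suffice to cover a square
of side larger than $n$. We prove this conjecture and determine the order
of the excess.
(i) If $n$ is a large integer and $0<\varepsilon\le\frac12$, then
$\cN(n+\varepsilon)\ge(n+\varepsilon)^2+cn^{3/5}$, where $c>0$ is
independent of $\varepsilon$.
(ii) For all $L\ge1$, one has $\cN(L)\le L^2+CL^{3/5}$, which improves the
exponent $\frac58$ of Wang, Dong, and Li.
(iii) Hence the least number of unit squares that cover some square of side
larger than $n$ is $n^2+\Theta(n^{3/5})$.
The lower bound combines a chord inequality along broken lines with a
transport equation for the positions of the squares modulo one. Both become
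effective after averaging over translations. The upper bound comes from an
explicit covering.

\medskip
\noindent{\it 2020 Mathematics Subject Classification.}
Primary 52C15; Secondary 05B40, 26B30.

\noindent{\it Key words and phrases.}
Covering by unit squares, Soifer's conjecture, translation averaging,
transport equation.
\end{abstract}

\section{Introduction}

In this article, a \emph{unit square} is a closed square of side one in the
plane, in any position and with any orientation. For a bounded measurable
set $G\subset\R^2$, let $\cN(G)$ be the least number of unit squares whose
union contains $G$, and call
$$
\cE(G):=\cN(G)-|G|
$$
the \emph{excess} of $G$. When $G=[0,L]^2$, we write $\cN(L)$ and $\cE(L)$.
Clearly $\cN(n)=n^2$ for every positive integer $n$. Soifer \cite{S} asked
what happens when the side is enlarged by an arbitrarily small amount, that
is, he asked for the size of
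$$
\Pi(n):=\min_{\varepsilon>0}\cN(n+\varepsilon).
$$

The square grid gives $\Pi(n)\le(n+1)^2$, but it is far from optimal.
In 1975, Erd\H{o}s and Graham \cite{EG} found, for the problem of packing,
that long stacks of slightly tilted squares fit a strip of non-integer width
with little loss. For coverings, Karabash and Soifer obtained the exponent
$\frac23$ in \cite{KS1} and $\frac7{11}$ in \cite{KS2}. Chung and Graham
\cite{CG1} proved $\cE(L)=O(L^{(3+\sqrt2)/7}\log L)$, and Wang et al.
\cite{WDL} proved $\cE(L)=O(L^{5/8})$. Recently, Bui \cite{B} and McClenagan
\cite{M} independently constructed packings that waste an area
$O(L^{3/5})$, a bound first announced in \cite{CG2}. As far as we know,
$\frac58$ has remained the best exponent for coverings.

Much less is known from below. Soifer \cite{S} conjectured that
$\Pi(n)-n^2$ is unbounded. Even the inequality $\Pi(n)\ge n^2+2$ has been
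established only for small $n$: by Januszewski \cite{J} for $n=2,3$, and
very recently by Sriswasdi \cite{Sr} for $n=4$. The latter article reports
no other progress on the conjecture. We refer to \cite{DLT} for further
small cases of the covering problem and to \cite{BL} for the analogous
question of Conway and Soifer on triangles. The closest asymptotic result
concerns packings. Roth and Vaughan \cite{RV} showed that, if
$L(L-\lfloor L\rfloor)>\frac16$, then every packing of $[0,L]^2$ wastes an
area of at least $c[L\dist(L,\Z)]^{1/2}$.

A bound of that form degenerates as $L$ approaches an integer, and this is
exactly the limit that defines $\Pi(n)$. Since $\varepsilon$ can be smaller
than any error term, the strict inequality $L>n$ has to enter through an
exact count. One must also deal with overlaps of arbitrary shape and
multiplicity.

We settle Soifer's conjecture and find the order of $\Pi(n)-n^2$.
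Our results are the following.
\begin{enumerate}
\item[(i)] If $L$ is large and $\eta:=\lceil L\rceil-L\ge L^{-1/2}$, then
$$
\cE(L)\gtrsim\eta^{2/5}L^{3/5};
$$
see Theorem \ref{thm-lower}. This bound does not deteriorate as $L$
decreases to an integer.
\item[(ii)] For all $L\ge1$, we have $\cE(L)\lesssim L^{3/5}$; see Theorem
\ref{thm-upper}.
\item[(iii)] Consequently,
$$
\Pi(n)-n^2\sim n^{3/5},
$$
and $\cE(L)\sim L^{3/5}$ for all large $L$ with
$0<L-\lfloor L\rfloor\le\frac12$; see Corollary \ref{cor-sharp}.
\end{enumerate}

The averaging in the proof of (i) resembles an idea of Jia and Yan
\cite[Subsection 5.6]{JY}, developed for perimeter formulas. They need an
inequality for the chord that a line cuts from a rotated square, and this
inequality fails for cuts near a vertex. They restore it by averaging over
translations common to all the squares. Common translations preserve
disjointness, so the local estimates can still be summed. We average over
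translations twice, although we need none of the theorems of \cite{JY}. First,
a broken line that follows the squares of a covering cuts almost full
chords, except for grazing cuts. We average over a disjoint family of such
lines, and the total weight of the grazing cuts is then bounded by the
excess. Second, we compare the covering with its own translates. The
comparison contains a term that we cannot control for a single translation,
but that can be integrated by parts after averaging.

Three ingredients have earlier sources. Proposition \ref{prop-tilt}
is a version for coverings of the basic lemma of \cite{RV}. The integration
by parts just mentioned is a form of the doubling of variables of
Kru\v{z}kov \cite{K} and of the commutator estimate of DiPerna and Lions
\cite{DL}. The test function $e^{2\pi i(x+y)}$ in Lemma \ref{lem-cell} goes
back to de Bruijn's argument on tilings by rectangles; see \cite{Wa}. The
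construction for (ii) adapts to coverings the quadrilateral packing of Bui
\cite{B}, to which the second algorithm in \cite{M} is closely related.

The article is arranged as follows.

In Section \ref{sec-tilt}, we show that the variation of the tilt of the
squares is controlled by their overlaps.

In Section \ref{sec-average}, we use translation averaging to improve the
resulting upper bound for the integral of the squared tilt; see Theorem
\ref{thm-energy}.

In Section \ref{sec-lower}, we bound the same integral from below by means
of broken lines, and we deduce (i).

In Section \ref{sec-upper}, we construct the covering in (ii), prove (iii),
and list some remaining questions.

We end with some conventions. The notation $a\lesssim b$, or $a=O(b)$, means
that $|a|\le Cb$ for an absolute constant $C$, and $a\sim b$ means that
$a\lesssim b\lesssim a$. The letters $c$ and $C$ denote positive absolute
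constants that may change between occurrences. We write $|G|$ for Lebesgue
measure, $\one_G$ for the indicator of $G$, and $B(p,r)$ for an open disc.
For $p=(p_1,p_2)$, we put
$\lfloor p\rfloor:=(\lfloor p_1\rfloor,\lfloor p_2\rfloor)$. Integrals
without a specified domain are taken over $\R^2$.

\section{The Tilt of a Covering and Its Variation}\label{sec-tilt}

In this section, we attach an angle to each point of the plane and estimate
its variation. Until the end of Section \ref{sec-lower}, we fix $L\ge2$, the
square $S:=[0,L]^2$, and a finite family $\cQ$ of unit squares that covers
$S$. Let
$$
W:=\#\cQ-L^2 .
$$
The complement of the interior of $S$ is the union of the four quadrants
\begin{equation}\label{eq-quadrants}
\begin{gathered}
(-\infty,0]\times[0,\infty),\qquad [0,\infty)\times[L,\infty),\\
[L,\infty)\times(-\infty,L],\qquad (-\infty,L]\times(-\infty,0].
\end{gathered}
\end{equation}
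We tile each quadrant by the unit grid that starts at its corner, and call
these tiles \emph{exterior squares}. Together with $\cQ$, they form a
covering $\cQ^*$ of the plane. Its multiplicity
$M:=\sum_{Q\in\cQ^*}\one_Q$ satisfies
$$
M\ge1\quad\text{and}\quad\int(M-1)=W .
$$
Until Section \ref{sec-upper}, the letter $Q$ denotes a member of $\cQ^*$.

\begin{definition}
\begin{enumerate}
\item[(i)] Let $c_Q=(a_Q,b_Q)$ be the center of $Q$. The \emph{tilt} of $Q$
is the angle $\theta_Q\in(-\frac\pi4,\frac\pi4]$ for which
$e_Q:=(\cos\theta_Q,\sin\theta_Q)$ is parallel to a side of $Q$. We compare
tilts by the distance
$d(\theta,\theta'):=\dist(\theta-\theta',\frac\pi2\Z)$.
\item[(ii)] Fix an enumeration of $\cQ^*$. For $q\in S$, let $Q(q)$ be the
first member of $\cQ$ that contains $q$. For $q\notin S$, let $Q(q)$ be the
first exterior square that contains $q$. Put $\theta(q):=\theta_{Q(q)}$.
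\item[(iii)] The \emph{local excess} at $p\in\R^2$ is
$$
\omega(p):=\int_{B(\lfloor p\rfloor,12)}(M-1).
$$
We say that $Q$ is \emph{near} $p$ if it meets $B(p,5)$.
\end{enumerate}
\end{definition}

The function $\omega$ is constant on each half-open cell of the lattice
$\Z^2$, and $\int\omega\lesssim W$. The disc in its definition contains
$B(p,10)$. Comparing areas, we see that
\begin{equation}\label{eq-count}
\text{at most $100\pi+\omega(p)$ members of $\cQ^*$ meet $B(p,8)$.}
\end{equation}

The basic estimate of this section is the following.

\begin{proposition}\label{prop-tilt}
There is an absolute constant $A\ge1$ such that, whenever $Q$ and $Q'$ are
near $p$,
$$
d(\theta_Q,\theta_{Q'})\le A\omega(p).
$$
\end{proposition}

\begin{proof}
Since $d\le\frac\pi4$, we may assume that $\omega(p)\le1$. Choose
orthonormal coordinates $(u,t)$ in which $c_Q$ and $c_{Q'}$ lie on the line
$t=0$. Consider the lines that contain a side of some square meeting
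$B(p,7)$. By \eqref{eq-count}, they have a bounded number of crossing
points. Hence some open interval $J\subset(0,\frac12)$, whose length is at
least an absolute constant $c_0$, contains the $t$-coordinate of no crossing
point. We may further assume that $\omega(p)<c_0^2$. We use twice that a
nonnegative affine function $\varphi$ on $J$ satisfies
\begin{equation}\label{eq-affine}
\int_J\varphi\ge\frac12|J|^2|\varphi'|.
\end{equation}

Let $P_1,\dots,P_m$ be the squares that meet the convex set
$U:=B(p,7)\cap\{t\in J\}$. Their number is bounded. They include $Q$ and
$Q'$, whose inscribed discs meet $U$. By the choice of $J$, the section of
$P_j$ over $J$ has the form
$$
\{(u,t):\ t\in J,\ l_j(t)\le u\le r_j(t)\}
$$
with affine $l_j$ and $r_j$. Moreover, any two of these $2m$ functions are
either identical or nowhere equal on $J$.

The two sides that bound a section are parallel or perpendicular. In the
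first case $r_j-l_j\ge1$, and in the second case $|r_j'-l_j'|\ge2$. Thus
each section has area at least $|J|^2>\omega(p)$, and so no section is
contained in another one. After relabeling, we therefore have $l_j<l_{j+1}$
and $r_j<r_{j+1}$ for all $j<m$. Since $U$ is connected and is covered by
the $P_j$, we also have $l_{j+1}\le r_j$. Now \eqref{eq-affine} gives
$$
\omega(p)\ge\int_J(r_j-l_{j+1})\ge\frac12c_0^2|r_j'-l_{j+1}'|
\ge\frac12c_0^2\,d(\theta_{P_j},\theta_{P_{j+1}}).
$$
The last step holds because the slopes are the tangents of the angles
between the sides and the $t$-axis. Summing over $j$ proves Proposition
\ref{prop-tilt}.
\end{proof}

We next smooth the tilt. Fix a nonnegative $\rho\in C_c^\infty(B(0,1))$ with
$\int\rho=1$. For $|\theta|\le\frac\pi4$, let
$$
\Lambda(\theta):=\operatorname{sgn}(\theta)
\tan\min\left\{|\theta|,\frac\pi4-|\theta|\right\}.
$$
Then $\Lambda$ is $2$-Lipschitz with respect to $d$, we have
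$|\Lambda|<\frac12$, and $\Lambda(\theta)=\tan\theta$ when
$|\theta|\le\frac\pi8$. Define
$$
s:=\rho*|\theta(\cdot)|\quad\text{and}\quad v:=\rho*\Lambda(\theta(\cdot)).
$$
Both functions are smooth and vanish outside $[-1,L+1]^2$.

\begin{corollary}\label{cor-smooth}
If $Q$ is near $p$ and $|q-p|\le1$, then
$$
\bigl|s(q)-|\theta_Q|\bigr|+|v(q)-\Lambda(\theta_Q)|
+|\nabla s(q)|+|\nabla v(q)|\lesssim\omega(p).
$$
In particular, $\|\nabla s\|_{L^1}+\|\nabla v\|_{L^1}\lesssim W$.
\end{corollary}

\begin{proof}
Both $|\theta|=d(\theta,0)$ and $\Lambda(\theta)$ are Lipschitz with respect
to $d$. By Proposition \ref{prop-tilt}, on $B(q,1)$ the functions
$|\theta(\cdot)|$ and $\Lambda(\theta(\cdot))$ differ from the constants
$|\theta_Q|$ and $\Lambda(\theta_Q)$ by $O(\omega(p))$. It remains to use
$\int\rho=1$ and $\int\nabla\rho=0$.
\end{proof}

\section{Self-Improvement of the Tilt Estimate via Translation Averaging}
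\label{sec-average}

This section shows that a covering with small excess cannot contain a large
region of slightly tilted squares. The precise statement is as follows.

\begin{theorem}\label{thm-energy}
For every $\delta\in(0,1]$,
$$
\int\min\{s,\delta\}^2\lesssim1+W\log L+L\delta+LW\delta^{3/2}.
$$
\end{theorem}

\begin{remark}\label{rem-crude}
Integrating $\partial_1s$ along horizontal lines gives $\int s\lesssim LW$,
and hence $\int\min\{s,\delta\}^2\lesssim LW\delta$. The point of Theorem
\ref{thm-energy} is to replace $\delta$ by $\delta^{3/2}$ in this estimate.
\end{remark}

To prove Theorem \ref{thm-energy}, we show that the centers of the squares,
taken modulo one, vary slowly on average. We then show that slowly varying
centers are incompatible with a persistent tilt.

\subsection{An Approximate Transport Equation}

Let $\tau\in(0,\frac1{100}]$ and
$\psi(\theta):=\min\{1,\max\{0,2-2|\theta|/\tau\}\}$. Define
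$$
f_Q(q):=\exp\bigl(2\pi i[q_1-(q-c_Q)\cdot e_Q]\bigr),\qquad
f(q):=\psi(\theta(q))f_{Q(q)}(q),
$$
and
$$
F:=\rho*f,\qquad \kappa:=\sec(\min\{s,\tau\})-1 .
$$
Then $|F|\le1$ and, by Corollary \ref{cor-smooth},
$\|\nabla\kappa\|_{L^1}\lesssim\tau W$. Since
$|(q-c_Q)\cdot((1,0)-e_Q)|\le|\theta_Q|/\sqrt2$ for $q\in Q$, we have
\begin{equation}\label{eq-phase}
|f_Q(q)-e^{2\pi ia_Q}|\le5|\theta_Q|\quad\text{for all }q\in Q.
\end{equation}

\begin{lemma}\label{lem-transport}
At every point of the plane,
$|\partial_1F+v\,\partial_2F+2\pi i\kappa F|\lesssim\omega/\tau$.
\end{lemma}

\begin{proof}
Fix $p$. The left-hand side is bounded, so we may assume that
$\omega(p)\le1$. Put $\phi(q):=\rho(p-q)$ and $g(q):=e^{2\pi iq_1}$, and
consider the operators with constant coefficients
$$
X:=\partial_1+v(p)\partial_2\quad\text{and}\quad
X_Q:=\partial_1+\tan\theta_Q\,\partial_2 .
$$
We have $X_Qf_Q=2\pi i(1-\sec\theta_Q)f_Q$. Two sides of $Q$ are parallel to
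the direction of $X_Q$, and $f_Q+g=0$ on the other two. Hence
$\int_QX_Q[\phi(f_Q+g)]=0$, that is,
$$
\int_Qf_Q\bigl[-X_Q\phi+2\pi i(\sec\theta_Q-1)\phi\bigr]=\int_QX_Q(\phi g).
$$
Let $Q$ meet $B(p,1)$, and multiply this identity by $\psi(\theta_Q)$. If
$\psi(\theta_Q)\ne0$, then $|\theta_Q|<\tau$. By Corollary \ref{cor-smooth},
we may then replace $X_Q$ by $X$ and $\sec\theta_Q-1$ by $\kappa(p)$, with
an error $O(\omega(p))$. By Proposition \ref{prop-tilt}, we may next replace
$\psi(\theta_Q)$ by $\psi(\theta(p))$ on the right-hand side, with an error
$O(\omega(p)/\tau)$. We sum over these $Q$, whose number is bounded by
\eqref{eq-count}. With $\widetilde f:=\sum_Q\psi(\theta_Q)f_Q\one_Q$, this
gives
$$
\int\widetilde f\,[-X\phi+2\pi i\kappa(p)\phi]
=\psi(\theta(p))\int M\,X(\phi g)+O(\omega(p)/\tau).
$$
Since $|\widetilde f-f|\le M-1$, the left-hand side equals
$XF(p)+2\pi i\kappa(p)F(p)+O(\omega(p))$. Since $\int X(\phi g)=0$, the
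integral on the right is $O(\omega(p))$. Lemma \ref{lem-transport} follows.
\end{proof}

\subsection{Averaging over Common Translations}

Let $\zeta_Q:=e^{2\pi i(a_Q+b_Q)}$ and $\zeta(q):=\zeta_{Q(q)}$.

\begin{proposition}\label{prop-pairs}
Let $R_0$ be an axis-parallel square of side at most $8L$, and let
$\lambda\ge1$. The set of pairs $(q,q')\in R_0\times\R^2$ with
$$
|q-q'|\le2\lambda\quad\text{and}\quad|\zeta(q)-\zeta(q')|>1
$$
has measure $O(L\lambda^2(\lambda+W\sqrt\lambda))$.
\end{proposition}

\begin{proof}
Let $\alpha(q):=e^{2\pi ia_{Q(q)}}$ and $\beta(q):=e^{2\pi ib_{Q(q)}}$. If
$|\zeta(q)-\zeta(q')|>1$, then $|\alpha(q)-\alpha(q')|>\frac12$ or
$|\beta(q)-\beta(q')|>\frac12$. The quarter turn $(x,y)\mapsto(y,L-x)$
preserves $S$ and the family of exterior squares, and it turns $b_Q$ into
the first coordinate of the center. It therefore suffices to treat the pairs
with $|\alpha(q)-\alpha(q')|>\frac12$.

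Take $\tau:=\frac1{100}\lambda^{-1/2}$. Fix $K\in C_c^\infty(B(0,5))$ with
$K\ge0$ and $K=1$ on $\overline{B(0,4)}$, and put
$K_\lambda(z):=\lambda^{-2}K(z/\lambda)$. For $p=(x,y)$ and $z\in\R^2$, let
$$
\Phi(p,z):=1-\re\bigl[F(p+z)\overline{F(p)}\bigr]\in[0,2],\qquad
D(x):=\int K_\lambda(z)\int_{\R}\Phi((x,y),z)\,dy\,dz .
$$

\step{1}{We show that $D(x)\lesssim\lambda+W\sqrt\lambda$ for every $x$.}
By \eqref{eq-quadrants}, $f=-1$ on $\{y>L\}\cup\{x<0,\ y>0\}$ and
$f=-e^{2\pi iL}$ on $\{y<0\}$. Thus, for $|z|\le5\lambda$, the function
$\Phi$ vanishes when $|y|$ is large, and it vanishes for $|y|\ge1+5\lambda$
when $x\le-1-5\lambda$. Hence $D$ is continuously differentiable, and
$D(x)\lesssim\lambda$ for $x\le-1-5\lambda$.

Applying Lemma \ref{lem-transport} at $p$ and at $p+z$, we obtain
\begin{equation}\label{eq-doubling}
\begin{aligned}
&\bigl|\partial_x\Phi+v(p)\partial_y\Phi
+[v(p+z)-v(p)]\partial_{z_2}\Phi\bigr|\\
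&\qquad\lesssim|\kappa(p+z)-\kappa(p)|+\frac{\omega(p)+\omega(p+z)}{\tau}.
\end{aligned}
\end{equation}
The term with $\partial_{z_2}\Phi$ is the one that requires an average in
$z$. Multiply by $K_\lambda(z)$ and integrate in $y$ and $z$. We integrate
by parts in $y$ in the second term on the left, and in $z_2$ in the third.
Together these two terms contribute
$$
-\iint\Phi\,\Bigl\{K_\lambda(z)[\partial_2v(p)+\partial_2v(p+z)]
+[v(p+z)-v(p)]\partial_2K_\lambda(z)\Bigr\}\,dy\,dz .
$$
We now integrate in $x$. We use $0\le\Phi\le2$, the inequality
$\|u(\cdot+z)-u\|_{L^1}\le|z|\|\nabla u\|_{L^1}$ for $u=v$ and $u=\kappa$,
and the bounds
$$
\int K_\lambda\lesssim1,\qquad\int|z||\nabla K_\lambda|\lesssim1,\qquad
\int|z|K_\lambda\lesssim\lambda .
$$
The result is
$$
\int_\R|D'(x)|\,dx\lesssim\|\nabla v\|_{L^1}+\lambda\|\nabla\kappa\|_{L^1}
+\frac1\tau\int\omega
\lesssim W\left(1+\lambda\tau+\frac1\tau\right)\lesssim W\sqrt\lambda .
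$$

\step{2}{We pass from $F$ to $\alpha$.}
Since $\int\rho=1$,
$$
\Phi(p,z)=\iint\rho(p-q)\rho(p+z-q')
\Bigl\{1-\re\bigl[f(q')\overline{f(q)}\bigr]\Bigr\}\,dq\,dq',
$$
and the expression in braces is nonnegative. We claim that it is at least
$\frac2{25}$ if $|\alpha(q)-\alpha(q')|>\frac12$. This is clear when
$f(q)f(q')=0$. Otherwise both tilts are smaller than $\frac1{100}$ in
absolute value, and \eqref{eq-phase} gives
$|f_{Q(q)}(q)-f_{Q(q')}(q')|\ge\frac25$. The claim follows because these two
numbers are unimodular and $0\le\psi\le1$.

Let $I$ be the projection of the $1$-neighborhood of $R_0$ on the $x$-axis.
If $q\in R_0$ and $|q-q'|\le2\lambda$, then $\rho(p-q)\rho(p+z-q')\ne0$
forces $p\in I\times\R$ and $|z|\le4\lambda$. Hence
$$
\int_{I\times\R}\int K_\lambda(z)\rho(p-q)\rho(p+z-q')\,dz\,dp=\lambda^{-2}.
$$
The measure of the pairs under consideration is therefore at most
$\frac{25}2\lambda^2\int_ID$. Since $|I|\lesssim L$, Step 1 finishes the
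proof of Proposition \ref{prop-pairs}.
\end{proof}

\subsection{A Cell Inequality}

We need the Sobolev--Poincar\'e inequality on a square $R$
\cite[Remark 3.50]{AFP}: if $u$ is smooth and $u_R$ is its mean over $R$,
then
\begin{equation}\label{eq-poincare}
\|u-u_R\|_{L^2(R)}\lesssim\|\nabla u\|_{L^1(R)},
\end{equation}
with a constant independent of $R$.

\begin{lemma}\label{lem-cell}
There is an absolute constant $\gamma>0$ with the following property. Let
$R$ be an axis-parallel square with integer vertices and side
$\lambda\ge64$. Suppose that
\begin{equation}\label{eq-good}
\int_R\omega\le\frac12\quad\text{and}\quad
\bigl|\{(q,q')\in R\times R:\ |\zeta(q)-\zeta(q')|>1\}\bigr|
\le\gamma\lambda^4 .
\end{equation}
Then $\int_Rs^2\lesssim1$.
\end{lemma}

\begin{proof}
Put $T:=\lambda s_R$. By \eqref{eq-poincare} and Corollary
\ref{cor-smooth}, $\int_R(s-s_R)^2\lesssim1$. It therefore suffices to prove
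that $T\lesssim1$.

\step{1}{We compare the individual tilts with $s_R$.}
The first condition in \eqref{eq-good} gives $\omega\le\frac12$ on $R$ and
$\int_R(M-1)\le\frac12$. Let $\frac12R$ and $\frac14R$ be the squares
concentric with $R$ of sides $\frac\lambda2$ and $\frac\lambda4$. Let
$\mathcal A$ consist of all $Q$ that meet $\frac12R$. These squares lie in
$R$, so $\#\mathcal A\le\lambda^2+1$. For $Q\in\mathcal A$, the sets
$Q\cap\{M=1\}$ are disjoint, have area at least $\frac12$, and consist of
points $q$ with $Q(q)=Q$. Since $\bigl||\theta(\cdot)|-s\bigr|\lesssim\omega$,
it follows that
\begin{equation}\label{eq-tilts}
\sum_{Q\in\mathcal A}(|\theta_Q|-s_R)^2
\le2\int_R(|\theta(q)|-s_R)^2\,dq\lesssim1 .
\end{equation}
In particular, $\sum_{Q\in\mathcal A}|\theta_Q|\lesssim\lambda(1+T)$.

\step{2}{We test the covering against $\xi(q):=e^{2\pi i(q_1+q_2)}$.}
Write $\sinc u:=\sin(\pi u)/(\pi u)$. Integrating along the two edge
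directions of $Q$, we find that $\int_Q\xi=-\zeta_QA_Q$, where
$$
A_Q:=-\sinc(\cos\theta_Q+\sin\theta_Q)\sinc(\cos\theta_Q-\sin\theta_Q).
$$
The two arguments lie in $[0,\sqrt2]$, on opposite sides of $1$, and each is
at a distance comparable to $|\theta_Q|$ from $1$. On this interval, $\sinc$
has a simple zero at $1$ and no other zero. Hence $A_Q\ge0$ and
$A_Q\sim\theta_Q^2$. In the same coordinates, each component of
$\int_Q(q-c_Q)\xi(q)\,dq$ contains one of the two $\sinc$ factors, so this
vector is $O(|\theta_Q|)$.

Choose a smooth $\chi$ supported in $\frac12R$ such that $0\le\chi\le1$,
$\chi=1$ on $\frac14R$, and $|\nabla^j\chi|\lesssim\lambda^{-j}$ for
$j=1,2$. Taylor's formula gives
$$
\int_Q\chi\xi=-\chi(c_Q)\zeta_QA_Q
+O\left(\frac{|\theta_Q|}\lambda+\frac1{\lambda^2}\right).
$$
The sum of the left-hand sides over $Q\in\mathcal A$ is
$\int M\chi\xi=\int\chi\xi+O(1)$. Two integrations by parts show that
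$\int\chi\xi=O(1)$. Thus, by Step 1,
\begin{equation}\label{eq-fourier}
\Bigl|\sum_{Q\in\mathcal A}\chi(c_Q)\zeta_QA_Q\Bigr|\lesssim1+T.
\end{equation}

\step{3}{We rule out cancellation in \eqref{eq-fourier}.}
By \eqref{eq-good} and Fubini's theorem, there is a unimodular $\zeta_0$
such that $|\zeta(q)-\zeta_0|\le1$ on $R$ outside a set of area
$\gamma\lambda^2$. Hence the family $\mathcal B$ of all $Q\in\mathcal A$
with $|\zeta_Q-\zeta_0|>1$ has at most $2\gamma\lambda^2$ members. The other
members of $\mathcal A$ satisfy $\re(\zeta_Q\overline{\zeta_0})\ge\frac12$.
Also, the squares with center in $\frac14R$ cover a square of side
$\frac\lambda4-2$, so there are at least $\lambda^2/32$ of them. Using
$A_Q\sim\theta_Q^2$ and \eqref{eq-tilts}, we obtain
\begin{align*}
\re\Bigl[\overline{\zeta_0}\sum_{Q\in\mathcal A}\chi(c_Q)\zeta_QA_Q\Bigr]
&\ge\frac12\sum_{Q\in\mathcal A}\chi(c_Q)A_Q-\frac32\sum_{Q\in\mathcal B}A_Q\\
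&\ge cT^2-C\gamma T^2-C .
\end{align*}
If $\gamma$ is small enough, this and \eqref{eq-fourier} give
$T^2\lesssim1+T$. Hence $T\lesssim1$, and Lemma \ref{lem-cell} is proved.
\end{proof}

\subsection{Proof of the Improved Estimate}

\begin{proof}[Proof of Theorem \ref{thm-energy}]
Choose an integer $m$ with $L+2\le2^m\le8L$, and let $R_0:=[-1,2^m-1]^2$.
This square contains the support of $s$. Call a dyadic subsquare of $R_0$
\emph{active} if its side is at least $64/\delta$ and it violates
\eqref{eq-good}. Starting from $R_0$, we split every active square that we
meet into its four children. The process ends with a partition of $R_0$.

A square $R$ of this partition either has side less than $64/\delta$ or
satisfies the hypotheses of Lemma \ref{lem-cell}. In both cases,
$\int_R\min\{s,\delta\}^2\lesssim1$. The number of squares in the partition
is at most one plus three times the number of active squares.

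Among the dyadic squares of side $\lambda$, at most $2\int\omega\lesssim W$
violate the first condition in \eqref{eq-good}. By Proposition
\ref{prop-pairs}, the number that violate the second condition is
$O(L\lambda^{-1}+LW\lambda^{-3/2})$. Summing over the powers of two
$\lambda\in[64/\delta,8L]$, we find that there are
$O(W\log L+L\delta+LW\delta^{3/2})$ active squares. This establishes Theorem
\ref{thm-energy}.
\end{proof}

\section{The Sharp Lower Bound and Soifer's Conjecture}\label{sec-lower}

The previous section limits the amount of tilt in a covering. We now show
that a covering with small excess needs a definite amount of tilt, however
little its side exceeds an integer. Comparing the two estimates gives the
following theorem.

\begin{theorem}\label{thm-lower}
There are absolute constants $c,L_0>0$ such that, if $L\ge L_0$ and
$\eta:=\lceil L\rceil-L\ge L^{-1/2}$, then
$$
\cE(L)\ge c\,\eta^{2/5}L^{3/5}.
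$$
\end{theorem}

The proof needs two lemmas on broken lines. Assume that $L\notin\Z$, and put
$$
k:=\lfloor L\rfloor,\qquad\eta:=k+1-L,\qquad\ell:=\frac Lk\in(1,2),\qquad
x_j:=j\ell\quad(-1\le j\le k+1).
$$

\subsection{A Disjoint Family of Broken Lines}

Given $y\in\R$, let $y_{-1}:=y_0:=y$ and, for $0\le j\le k$, define
recursively
$$
p_j:=(x_j,y_j),\qquad Q_j:=Q(p_j),\qquad\theta_j:=\theta_{Q_j},\qquad
y_{j+1}:=y_j+\ell\Lambda(\theta_j).
$$
Let $\Gamma_y$ be the function on $[x_{-1},x_{k+1}]$ that takes the value
$y_j$ at $x_j$ and is affine between consecutive points $x_j$. Its
\emph{cost} is
$$
\Omega(y):=\sum_{j=0}^k\omega(p_j)
+\int_{x_{-1}}^{x_{k+1}}\bigl[M(x,\Gamma_y(x))-1\bigr]\,dx .
$$

We must exclude the lines that graze a square. For $0\le j\le k$, let
$V_j\subset\R$ consist of $0$, $L$, and the following heights for every $Q$
that meets the line $x=x_j$:
\begin{enumerate}
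\item[(a)] the endpoints of the chord $Q\cap\{x=x_j\}$;
\item[(b)] the points at which $x=x_j$ crosses the two lines that contain
the sides of $Q$ parallel to $e_Q$.
\end{enumerate}
The points in (b) are within distance $\sqrt2$ of the chord. By (a), the
square $Q((x_j,y))$ is constant as $y$ runs over a component of
$\R\setminus V_j$. With $A$ as in Proposition \ref{prop-tilt}, let
$$
E_j:=\{y\in\R:\ \dist(y,V_j)\le4A\omega(x_j,y)\}
$$
and
$$
Y:=\left\{y\in\left[\frac L4,\frac{3L}4\right]:\
y_j\notin E_j\text{ for all }0\le j\le k\right\}.
$$

\begin{lemma}\label{lem-lines}
For each $x\in[x_{-1},x_{k+1}]$, the map $y\mapsto\Gamma_y(x)$ is injective
on $Y$ and preserves Lebesgue measure there. Moreover,
$$
|Y|\ge\frac L2-CW\quad\text{and}\quad\int_Y\Omega(y)\,dy\lesssim W.
$$
\end{lemma}

\begin{proof}
The integers $\lfloor x_j\rfloor$ are distinct, so
\begin{equation}\label{eq-slices}
\sum_{j=0}^k\int_\R\omega(x_j,y)\,dy\le\int\omega\lesssim W.
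\end{equation}
On an interval $I=[m,m+1)$ with $m\in\Z$, the function $\omega(x_j,\cdot)$
has a constant value $\omega_I$. If $4A\omega_I\le1$, then by
\eqref{eq-count} only a bounded number of points of $V_j$ lie within
distance $1$ of $I$, and hence $|E_j\cap I|\lesssim\omega_I$. This
inequality is trivial if $4A\omega_I>1$. Thus \eqref{eq-slices} gives
$\sum_j|E_j|\lesssim W$.

For $0\le r\le\ell$, consider the map
$y\mapsto y+r\Lambda(\theta(x_j,y))$. Suppose that it takes the same value
at $y\notin E_j$ and at $y'$. Then $|y-y'|\le2$, so both selected squares
are near $(x_j,y)$. Proposition \ref{prop-tilt} gives
$$
|y-y'|\le4A\omega(x_j,y)<\dist(y,V_j).
$$
Hence the selected squares coincide, and $y=y'$. So this map is injective on
$\R\setminus E_j$. It is a translation on each component of
$\R\setminus V_j$, and therefore it preserves measure on $\R\setminus E_j$.
Composing such maps proves the first assertion.

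The same argument shows that the set of starting heights for which $j$ is
the first index with $y_j\in E_j$ has measure at most $|E_j|$. This gives
the bound for $|Y|$. Finally, the first assertion, \eqref{eq-slices}, and
$\int(M-1)=W$ give the bound for $\int_Y\Omega$. Lemma \ref{lem-lines} is
proved.
\end{proof}

\subsection{The Chord Inequality}

\begin{lemma}\label{lem-chord}
If $y\in Y$ and $A\Omega(y)\le\frac18$, then
$$
\max_{0\le j\le k}|\theta_j|\le A\Omega(y)\quad\text{and}\quad
\frac12\sum_{j=0}^k\theta_j^2\ge\eta-A\Omega(y).
$$
\end{lemma}

\begin{proof}
Put $\theta_{-1}:=0$.

\step{1}{We show that consecutive squares $Q_j$ are distinct members of
$\cQ$.}
An exterior square contains $p_0$, and $Q_{j-1}$ is near $p_j$ for $j\ge1$.
Hence Proposition \ref{prop-tilt} gives
$d(\theta_j,\theta_{j-1})\le A\omega(p_j)$ for $0\le j\le k$. Summing, we
get $|\theta_j|\le A\Omega(y)\le\frac18$. Consequently,
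$\Lambda(\theta_j)=\tan\theta_j$ and
\begin{equation}\label{eq-turn}
|\theta_j-\theta_{j-1}|\le A\omega(p_j).
\end{equation}
Moreover, $|y_j-y|\le L\tan\frac18\le\frac L4$ for $0\le j\le k$. Thus
$p_j\in S$, and so $Q_j\in\cQ$. Finally, for $j<k$,
$$
p_{j+1}-p_j=\ell\sec\theta_j\,e_{Q_j}.
$$
This vector is parallel to a side of $Q_j$ and is longer than $1$. Hence
$p_{j+1}\notin Q_j$, and $Q_{j+1}\ne Q_j$. The argument uses only that
$\ell>1$, and not the size of $\ell-1$.

\step{2}{We show that the broken line cuts an almost full chord from each
$Q_j$.}
Let $h_j$ be the measure of the set of all $x\in[x_{j-1},x_{j+1}]$ with
$(x,\Gamma_y(x))\in Q_j$, and let
$u:=(p_j-c_{Q_j})\cdot e_{Q_j}\in[-\frac12,\frac12]$. To the right of $p_j$,
the line has direction $e_{Q_j}$, so it stays in $Q_j$ for a length
$\frac12-u$. To the left of $p_j$, it consists of the points
$$
p_j-r(\cos\theta_{j-1},\sin\theta_{j-1}).
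$$
Let $0\le r\le\frac12+u$. The coordinate of such a point along $e_{Q_j}$,
measured from $c_{Q_j}$, lies in $[-\frac12,u]$. By \eqref{eq-turn}, its
perpendicular coordinate differs from that of $p_j$ by at most
$A\omega(p_j)$. Since $y_j\notin E_j$, the distance from $p_j$ to either
side of $Q_j$ parallel to $e_{Q_j}$ exceeds
$4A\omega(p_j)\cos\theta_j\ge A\omega(p_j)$. The point therefore belongs to
$Q_j$. We conclude that
\begin{equation}\label{eq-chord}
h_j\ge\left(\frac12-u\right)\cos\theta_j
+\left(\frac12+u\right)\cos\theta_{j-1}
\ge1-\frac{\theta_j^2}2-A\omega(p_j).
\end{equation}

\step{3}{We add up the chords.}
A point $x\in(x_j,x_{j+1})$ can contribute only to $h_j$ and $h_{j+1}$. By
Step 1 and the pointwise inequality
$\sum_{Q\in\cQ}\one_Q\le\one_S+M-1$, we have
$$
\sum_{j=0}^kh_j\le L+\int_{x_{-1}}^{x_{k+1}}
\bigl[M(x,\Gamma_y(x))-1\bigr]\,dx .
$$
There are $k+1=L+\eta$ terms on the left. Inserting \eqref{eq-chord} and
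using $A\ge1$, we obtain Lemma \ref{lem-chord}.
\end{proof}

Averaging Lemma \ref{lem-chord} over the starting height gives the following
counterpart of Theorem \ref{thm-energy}.

\begin{proposition}\label{prop-need}
There are absolute constants $c_1,C_1>0$ such that, if $L\notin\Z$ and
$W\le c_1\eta L$, then
$$
\int\min\left\{s,\frac{C_1W}L\right\}^2\ge\frac{\eta L}{16}.
$$
\end{proposition}

\begin{proof}
If $c_1$ is small, Lemma \ref{lem-lines} and Chebyshev's inequality provide
an absolute constant $C_2$ and a set $Y'\subset Y$ with $|Y'|\ge\frac L4$ on
which $\Omega\le C_2W/L$. Decrease $c_1$ so that $AC_2c_1\le\frac18$. For
$y\in Y'$, we then have $A\Omega(y)\le\frac\eta8$, and Lemma \ref{lem-chord}
gives $\sum_j\theta_j^2\ge\eta$.

Let $0\le r<1$. By Corollary \ref{cor-smooth},
$$
\bigl|s(x_j+r,y_j)-|\theta_j|\bigr|\lesssim\omega(p_j).
$$
Hence $s(x_j+r,y_j)\le\delta:=C_1W/L$ for a suitable absolute constant
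$C_1$, and
$$
\eta\le\sum_{j=0}^k\theta_j^2
\le2\sum_{j=0}^k\min\{s(x_j+r,y_j),\delta\}^2+C\Omega(y)^2 .
$$
After decreasing $c_1$ once more, the last term is at most $\frac\eta2$. We
integrate over $r\in[0,1)$ and $y\in Y'$. The strips
$[x_j,x_j+1)\times\R$ are disjoint, and each map $y\mapsto y_j$ is injective
and measure preserving on $Y'$. This yields Proposition \ref{prop-need}.
\end{proof}

\subsection{Proof of the Lower Bound}

\begin{proof}[Proof of Theorem \ref{thm-lower}]
Let $\cQ$ be an optimal covering, so that $W=\cE(L)$. We may assume that
$W\le\eta^{2/5}L^{3/5}$. Since $\eta\ge L^{-1/2}$, this implies
$W\le\eta L^{9/10}$. For large $L$, Proposition \ref{prop-need} therefore
applies. It shows in particular that $W>0$, so
$\delta:=C_1W/L$ lies in $(0,1]$. Together with Theorem \ref{thm-energy}, it
gives
$$
\eta L\lesssim1+W\log L+W^{5/2}L^{-1/2}.
$$
Here $1+W\log L\lesssim\eta L^{9/10}\log L$, which can be absorbed into the
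left-hand side when $L$ is large. Thus $W^{5/2}\gtrsim\eta L^{3/2}$, as
asserted in Theorem \ref{thm-lower}.
\end{proof}

\begin{remark}
If Remark \ref{rem-crude} is used in place of Theorem \ref{thm-energy}, the
same argument gives $\Pi(n)-n^2\gtrsim n^{1/2}$. Hence Sections
\ref{sec-tilt} and \ref{sec-lower} already prove Soifer's conjecture, and
Section \ref{sec-average} supplies the optimal exponent.
\end{remark}

\section{An Explicit Covering and the Optimal Exponent}\label{sec-upper}

We now show that the exponent in Theorem \ref{thm-lower} cannot be
increased.

\begin{theorem}\label{thm-upper}
For every $L\ge1$, we have $\cE(L)\lesssim L^{3/5}$.
\end{theorem}

We use three elementary facts.
\begin{enumerate}
\item[(F1)] The excess is subadditive over finite unions of sets whose
pairwise intersections are null.
\item[(F2)] A set contained in a strip of width one, whose projection on the
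direction of the strip lies in an interval of length $a>0$, is covered by
$\lceil a\rceil$ unit squares.
\item[(F3)] A convex set $G$ satisfies
$\cE(G)\lesssim1+\operatorname{diam}G$. To see this, cover it by the squares
of the unit grid that meet it.
\end{enumerate}

The first lemma covers a quadrilateral by tilted rows and vertical columns
that meet along a staircase. This arrangement follows \cite{B}.

\begin{lemma}\label{lem-quad}
Let $0<\sigma\le10^{-3}$, $\sqrt\sigma\le t\le2\sqrt\sigma$, and
$w\ge8/\sigma$. There are $H\in[\frac w{12},4w]$ and $t'\in[t,t+4\sigma]$
such that
$$
G:=\{(x,y):\ 0\le x\le w+\sigma y,\ tx\le y\le H+t'x\}
$$
satisfies $\cE(G)\lesssim w\sqrt\sigma+1/\sigma$.
\end{lemma}

\begin{proof}
\step{1}{We choose the parameters.}
Let $\mu:=\sqrt{1+t^2}$, so that $\frac\sigma3\le\mu-1\le2\sigma$. The lines
$y=tx+i\mu$, where $i=0,1,2,\dots$, are one unit apart. They meet the line
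$x=w+\sigma y$ at the abscissas
$$
X_i:=X_0+i\Delta,\quad\text{where}\quad
X_0:=\frac w{1-\sigma t}\quad\text{and}\quad
\Delta:=\frac{\sigma\mu}{1-\sigma t}.
$$
Put
$$
n_1:=\lfloor\mu X_1+t\rfloor,\qquad
\beta:=\frac{\mu X_1+t-n_1}{\mu-1},\qquad
\nu:=\frac{\mu\Delta}{\mu-1},\qquad
j_i:=\lceil\beta+\nu i\rceil .
$$
Then $0\le(\mu-1)\beta<1$, $\beta\le3/\sigma$, and $\frac12\le\nu\le6$. Let
$I$ be the least index with $j_I>X_I$; it exists because $\nu>\Delta$. From
$w\le X_I<\beta+\nu I+1$ we get $I\ge\frac w{12}$. From
$\nu(I-1)\le j_{I-1}\le X_{I-1}$ we get $I\le3w+1$. Also,
$$
X_I-7<j_{I-1}\le2w .
$$
Finally, let $t':=t+(\mu-1)/\nu$, and choose $H\in[I+1,I+2)$ so that
$$
n_2:=H+t'+\frac{(\mu-1)\beta}\nu\ \text{ is an integer.}
$$
The asserted bounds for $H$ and $t'$ hold.

\step{2}{We divide $G$ into rows, columns, and a small remainder.}
For $0\le i<I$, define the row
$$
R_i:=\{j_i\le x\le w+\sigma y,\ i\mu\le y-tx\le(i+1)\mu\}.
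$$
For an integer $j$ with $0\le j<j_{I-1}$, let $i(j)$ be the least $i\ge0$
with $j_i>j$, and define the column
$$
K_j:=\{j\le x\le j+1,\ tx+i(j)\mu\le y\le H+t'x\}.
$$
On $R_i$ we have $x\ge\nu i$, and hence
$y-t'x\le(i+1)\mu-(\mu-1)i\le H$. On $K_j$ we have
$x\le j_{i(j)}\le X_{i(j)}$, and hence $x\le w+\sigma y$. Thus all the rows
and columns lie in $G$. Since the sequence $j_i$ is nondecreasing, they have
disjoint interiors. They cover $G$ except for a set of points with
$$
x\ge j_{I-1}\quad\text{and}\quad b:=y-tx-I\mu\ge0 .
$$
For such a point of $G$, the inequality $x\le w+\sigma y$ gives
$x\le X_I+2\sigma b\le\beta+\nu I+1+2\sigma b$. The inequality
$y\le H+t'x$ then gives
$$
b\le2-(\mu-1)I+\frac{\mu-1}\nu x
\le2+\frac{\mu-1}\nu(\beta+1+2\sigma b).
$$
Hence $b\le5$ and $X_I-7\le x\le X_I+1$. So the remainder has bounded
diameter, and $O(1)$ unit squares cover it.

\step{3}{We estimate the excess of the rows and the columns.}
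The row $R_i$ has area at least $\mu(X_i-j_i)$. Its projection on the
direction $(1,t)$ has length
$$
\mu(X_{i+1}-j_i)+t=(n_1-j_i)-(\mu-1)(j_i-\beta-\nu i).
$$
This is less than the integer $n_1-j_i$ by an amount in $[0,\mu-1)$. By
(F2),
$$
\cE(R_i)\le(\mu-1)+\mu\Delta+t\lesssim\sqrt\sigma .
$$

The vertical projection of $K_j$ lies in an interval of length
$$
\lambda_j:=H+t'+(t'-t)j-i(j)\mu,
$$
and $|K_j|\ge\lambda_j-t'$. For each of the $O(1/\sigma)$ indices $j<j_0$,
we have $i(j)=0$, and (F2) gives $\cE(K_j)\le2$. If $j\ge j_0$, then $i(j)$
is the least integer $i$ with $\beta+\nu i>j$. Hence
$\vartheta_j:=i(j)-(j-\beta)/\nu$ lies in $(0,1]$, and the choices of $t'$
and $H$ give
$$
\lambda_j=n_2-i(j)-(\mu-1)\vartheta_j .
$$
Here $n_2-i(j)$ is a positive integer. By (F2),
$\cE(K_j)\le(\mu-1)+t'\lesssim\sqrt\sigma$.

There are $O(w)$ rows and columns in all, so Lemma \ref{lem-quad} follows
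from (F1).
\end{proof}

The slope changes from $t$ to $t'$ across each quadrilateral. We now stack
the quadrilaterals in a trapezoid that is wide enough to keep the total
change small.

\begin{lemma}\label{lem-trapezoid}
Let $h$ be sufficiently large, $h^{-1/2}\le\sigma\le3h^{-1/2}$, and
$100h^{3/4}\le m\le200h^{3/4}$. Then
$$
T:=\{(x,y):\ 0\le y\le h,\ 0\le x\le m+\sigma y\}
$$
satisfies $\cE(T)\lesssim h^{3/4}$.
\end{lemma}

\begin{proof}
Let $b_0:=0$ and $t_0:=\sqrt\sigma$. Suppose that $b_r\in[0,h]$ and
$t_r\in[\sqrt\sigma,2\sqrt\sigma]$ have been defined. Apply Lemma
\ref{lem-quad} with $t=t_r$ and $w=m+\sigma b_r\in[m,2m]$, and put
$b_{r+1}:=b_r+H$ and $t_{r+1}:=t'$. Then
$$
G_r:=\{0\le x\le m+\sigma y,\ b_r+t_rx\le y\le b_{r+1}+t_{r+1}x\}
$$
is a translate of the quadrilateral in that lemma. It has diameter $O(m)$
and excess $O(h^{1/2})$.

We continue as long as $G_r\subset T$. This inclusion implies
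$b_{r+1}\le h$, and hence $r+1\le12h/m$. Therefore
$$
t_{r+1}-t_0\le\frac{48\sigma h}m\le\frac{48\sqrt3}{100}\sqrt\sigma
<\sqrt\sigma,
$$
so the next step is permitted. Let $r_*$ be the first index with
$G_{r_*}\not\subset T$. Then $r_*\lesssim h^{1/4}$ and $b_{r_*}\ge h-Cm$.

The trapezoid is the union of $G_0,\dots,G_{r_*-1}$ and the two convex sets
$T\cap\{y\le t_0x\}$ and $T\cap\{y\ge b_{r_*}+t_{r_*}x\}$, both of diameter
$O(m)$. By (F1) and (F3), $\cE(T)\lesssim h^{1/4}h^{1/2}+m\lesssim h^{3/4}$.
Lemma \ref{lem-trapezoid} is proved.
\end{proof}

The reduction from a square to trapezoids is the usual one from \cite{EG}.

\begin{proof}[Proof of Theorem \ref{thm-upper}]
We may assume that $L$ is large. Choose $h\in[L^{4/5},L^{4/5}+1)$ with
$L-h\in\Z$. The square $[0,L]^2$ splits into a square of side $L-h$, which
has excess zero, and two rectangles congruent to $[0,L']\times[0,h]$ with
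$L'\in\{L,L-h\}$. It suffices to cover such a rectangle.

Choose $\sigma>0$ so that
$$
h\sqrt{1+\sigma^2}+\sigma=\lceil h\rceil+1 .
$$
Then $h^{-1/2}\le\sigma\le3h^{-1/2}$. Put $m:=100h^{3/4}$, and cut the
rectangle along the lines
$$
x=m+r\sqrt{1+\sigma^2}+\sigma y,\qquad r=0,1,\dots,r_1,
$$
where $r_1$ is the largest integer such that
$m':=L'-m-r_1\sqrt{1+\sigma^2}-\sigma h\ge m$. Consecutive lines are one
unit apart. The parallelogram between them has area $h\sqrt{1+\sigma^2}$,
and its projection on the direction of the lines has length
$\lceil h\rceil+1$. By (F2), its excess is at most $\sigma$.

The two end pieces are congruent to trapezoids as in Lemma
\ref{lem-trapezoid}, with widths $m$ and $m'\le m+2$. By (F1), the excess of
the rectangle is $O(L\sigma+h^{3/4})=O(L^{3/5})$. This proves Theorem
\ref{thm-upper}.
\end{proof}

Together, the two bounds determine the order of the excess.

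\begin{corollary}\label{cor-sharp}
For all positive integers $n$,
$$
\Pi(n)-n^2\sim n^{3/5}.
$$
Moreover, $\cE(L)\sim L^{3/5}$ for all sufficiently large $L$ with
$0<L-\lfloor L\rfloor\le\frac12$.
\end{corollary}

\begin{proof}
The second assertion follows from Theorems \ref{thm-lower} and
\ref{thm-upper}. Since $\cN(L)$ is nondecreasing in $L$, it implies
$\Pi(n)\ge n^2+cn^{3/5}$ for large $n$. For the remaining $n$, comparison of
areas gives $\Pi(n)\ge n^2+1$. In the other direction, Theorem
\ref{thm-upper} gives $\Pi(n)\le\cN(n+\frac1n)\le n^2+Cn^{3/5}$.
\end{proof}

We have not tried to make the constants explicit. Thus Corollary
\ref{cor-sharp} gives $\Pi(n)\ge n^2+2$ for all large $n$, but it does not
decide this inequality for a given small $n$. Also, our two bounds do not
match when $\lceil L\rceil-L$ tends to zero. Finally, Proposition
\ref{prop-tilt} has no direct analogue for cubes in $\R^3$, where adjacent
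layers can be rotated against each other without any overlap.

\begin{openproblem}
Does $n^{-3/5}[\Pi(n)-n^2]$ converge? What is the order of $\cE(L)$ when
$\lceil L\rceil-L\to0$? What is the corresponding exponent for coverings by
unit cubes in higher dimensions?
\end{openproblem}

\end{document}
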